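\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Diff{\textup{Diff}}
\newcommand\Symp{\textup{Symp}}
\newcommand\Top{\textup{Top}}
\newcommand\id{\mathrm{Id}}
\newcommand\del{\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Smoothing topological symplectic manifolds:\\ Two examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that smoothings of topological symplectic manifolds need not exist and need not be unique. In every even dimension at least $90$ there is a closed topological symplectic manifold which is not homeomorphic to any smooth manifold. In every even dimension at least $46$ there are two closed smooth symplectic manifolds which are symplectically homeomorphic but not diffeomorphic.

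The ingredients are a family of diffeomorphisms of the $6$-disk with essential derivative, a symplectic version of the plumbing pairing, and a symplectic version of the Alexander trick.
\end{abstract}

\section{Introduction}

A homeomorphism between open subsets of $\R^{2n}$ is \emph{symplectic} if, on each relatively compact open set, it and its inverse are uniform limits of symplectic embeddings. By the Eliashberg--Gromov theorem, a diffeomorphism with this property preserves the symplectic form. This leads to the notion of a \emph{topological}, or $C^0$, \emph{symplectic manifold}: a topological manifold with an atlas whose transition maps are symplectic homeomorphisms. A homeomorphism between two such manifolds is symplectic if it is so in small charts around each point. See \cite{B-O, H-L-S} for background.

Every smooth symplectic manifold is an example, and there are two basic questions about the converse.
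\begin{enumerate}
\item Does every closed topological symplectic manifold carry a smooth symplectic structure?
\item Are symplectically homeomorphic closed symplectic manifolds symplectomorphic?
\end{enumerate}
The first is best known through a special case, usually attributed to Hofer, which asks whether a sphere of dimension greater than two can be a topological symplectic manifold. On the side of rigidity, Cristofaro-Gardiner and Zhang \cite{CG-Z} showed that a topological symplectic structure determines a bi-Lipschitz structure. We know of no earlier answer to either question. We answer both negatively, with obstructions that already appear in the underlying smooth topology.

\begin{theorem}\label{thm:existence}
In every even dimension at least $90$ there is a closed topological symplectic manifold which is not homeomorphic to a smooth manifold.
\end{theorem}

For the second question, let $H$ be the circle bundle over $T^2$ with Euler number $7$. The manifold $H\times S^1$ is symplectic by Thurston's construction \cite{T}, and hence so is its product with an even-dimensional torus.

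\begin{theorem}\label{thm:uniqueness}
For $2n\geq 46$, the symplectic manifold $N=H\times T^{2n-3}$ is symplectically homeomorphic to a closed smooth symplectic manifold which is not diffeomorphic to $N$.
\end{theorem}

In particular, local approximations cannot always be assembled into global ones:

\begin{corollary}
There is a homeomorphism between closed symplectic manifolds which is locally a uniform limit of symplectic embeddings, but is not homotopic to a diffeomorphism.
\end{corollary}

Our starting point is the work of Crowley, Schick and Steimle \cite{C-S-S2} on the derivative map
\[ d\colon \Diff_c(\R^l)\to \Omega^l O_l. \]
They take a family of diffeomorphisms given by the plumbing commutators of Milnor and Antonelli--Burghelea--Kahn \cite{A-B-K}, and use its associated homotopy sphere to detect its derivative. We use the connection between plumbing, derivatives and homotopy spheres in the opposite direction. We form a commutator of symplectomorphisms out of a family $g$ of diffeomorphisms and a family $a$ of unitary matrices. The derivative of $g$ then forces the commutator to have a non-zero smoothing invariant. Regluing a symplectic manifold along this commutator changes its smooth structure, while an Alexander trick shows that its topological symplectic structure is unchanged.

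The closest earlier construction is the unitary plumbing pairing of Casals, Keating and Smith \cite{C-K-S}. It produces exotic symplectomorphisms of a disk for a non-standard symplectic form, whereas the Alexander trick needs the standard form. Cotangent lifts of exotic diffeomorphisms were used by Dimitroglou Rizell and Evans \cite{DR-E}. Hajduk and Tralle \cite{H-T} studied mapping tori as a possible source of symplectic exotic tori.

\section{Proofs}\label{s:proofs}

We fix some notation, state four lemmas and derive the theorems from them. The lemmas are proved afterwards.

Write $P^m=S^{m-1}\cup_7 e^m$ for the mod $7$ Moore space. The space $\Top/O$ is an infinite loop space, and $BO\to B\Top$ is a principal fibration with this fibre \cite{B-V}. Two vector bundle structures on a stable microbundle therefore differ by a map to $\Top/O$, and these differences are natural and additive. Two smooth structures on a manifold of dimension at least five are concordant if and only if their difference is null-homotopic \cite[Essay IV]{K-S}.

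Let $h$ be a homeomorphism of a smooth manifold, or a continuous family of homeomorphisms. Comparing the vertical tangent bundle with its pull-back by $h$ gives a map $\kappa(h)$ from the total space to $\Top/O$. It is trivialised wherever $h$ is a family of diffeomorphisms, and compatibly with these trivialisations
\begin{equation}\label{eq:cocycle}
\kappa(h\circ h')\simeq \kappa(h)\circ h'+\kappa(h').
\end{equation}
A based family $\Phi\colon L\to\Diff_c(\R^d)$ can be joined to the identity through compactly supported homeomorphisms. By the Alexander trick this isotopy is unique up to homotopy. Applying $\kappa$ to it defines the \emph{Morlet class}
\[ M(\Phi)\in[\Sigma^{d+1}L,\Top/O]. \]
When $L$ is a sphere, $M$ is Gromoll's map to the group of homotopy spheres $\Theta_*=\pi_*(\Top/O)$.

The first lemma is the symplectic plumbing pairing. In it, $J$ denotes the stable $J$-homomorphism.

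\begin{lemma}\label{lem:plumbing}
Let $L$ be a finite based complex, let $g\colon\Sigma^{2m}L\to\Diff_c(\R^l)$ be a based map and let $a\in\pi_{k+l}U(m)$, where $k\geq0$. There are a based map and a class
\[ \Phi\colon \Sigma^kL\to\Symp_c(\R^{2l+2m}),\qquad \gamma\in[\Sigma^{l+2m+1}L,\Top/O], \]
such that $M(\Phi)=\pm J(a)\cdot\gamma$ and the image of $\gamma$ in $[\Sigma^{l+2m+1}L,BO]=[\Sigma^{l+2m}L,O]$ is $\pm2$ times the stabilised derivative of $g$.
\end{lemma}

The next two lemmas provide a non-trivial value of the pairing.

\begin{lemma}\label{lem:derivative}
There is a map $g\colon P^{25}\to\Diff_c(\R^6)$ whose stabilised derivative is non-zero in $[P^{31},O]\cong\Z/7$.
\end{lemma}

\begin{lemma}\label{lem:alpha}
Let $\alpha_1\in\pi_{11}^s$ have order $7$. Then multiplication by $\alpha_1$ is an injection $[P^{32},\Top/O]\to[P^{43},\Top/O]$.
\end{lemma}

Apply Lemma \ref{lem:plumbing} with $l=m=6$, $k=5$, $L=P^{13}$, the map $g$ of Lemma \ref{lem:derivative} and a generator $a$ of $\pi_{11}U(6)=\pi_{11}U$. Then $\gamma\neq0$, because its image in $[P^{31},O]$ is non-zero. Since $J(a)$ generates $\pi_{11}^s\cong\Z/504$, Lemma \ref{lem:alpha} gives
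\begin{equation}\label{eq:Phi}
\Phi\colon P^{18}\to\Symp_c(\R^{24})\qquad\text{with}\qquad 0\neq M(\Phi)\in[P^{43},\Top/O].
\end{equation}

The last lemma is the Alexander trick. Let $Q$ be a symplectic manifold and let $c\colon Q\to P^{18}$ send the complement of a compact set to the base point. Put $V=Q\times\R^{24}$, and give $\R^2\times V$ the form $\omega=d\tau\wedge dt+\omega_V$.

\begin{lemma}\label{lem:alexander}
There are a compact set $K\subset Q\times\{|x|<\tfrac14\}$, a symplectomorphism $\varphi$ of $V$ supported in $K$, and a homeomorphism
\[ \Psi\colon\R^2\times V\to\R^2\times V,\qquad \Psi(\tau,t,v)=\bigl(\tau+h(t,v),\,t,\,\psi_t(v)\bigr), \]
with the following properties.
\begin{enumerate}
\item[(a)] $\Psi$ is the identity if $t\leq\frac13$ or $v\notin K$, and $\Psi=\id\times\varphi$ if $t\geq\frac23$.
\item[(b)] $\Psi$ and $\Psi^{-1}$ are uniform limits of symplectomorphisms.
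\item[(c)] Relative to the regions in (a), $\kappa(\Psi)$ is the pull-back of $\pm M(\Phi)$ along the collapse map $\R_\tau\times\R_t\times Q\times\R^{24}\to S^1\wedge P^{18}\wedge S^{24}$ defined by $c$.
\item[(d)] If $\omega_V=d\lambda_V$, then $\varphi^*\lambda_V-\lambda_V=dS$ for a function $S$ supported in $K$.
\end{enumerate}
\end{lemma}

We use $\Psi$ to define a \emph{new} smooth symplectic structure on $\R\times\R/\Z\times V$. On $\{0<t<1\}$ it is the pull-back of the old structure by $\Psi$. Where $t\notin[\frac13,\frac23]$ or $v\notin K$, it is the old structure. The two prescriptions agree on their overlap by (a). By (b), the transition map between an old Darboux chart and a sufficiently small new one is a symplectic homeomorphism. Part (c) computes the difference of the two smooth structures.

\begin{proof}[Proof of Theorem \ref{thm:uniqueness}]
We have $H_1(H)\cong\Z^2\oplus\Z/7$. By the Hurewicz theorem, the inclusion of the torsion summand is induced by a map $P^4\to\Sigma^2H$. Since $\pi_4P^4=0$ and $\Sigma^2H$ has dimension five, the projection onto this summand is induced by a map $\Sigma^2H\to P^4$. Thus $P^4$ is a homotopy retract of $\Sigma^2H$.

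Take $Q=H\times T^{2n-29}$, and let $c$ be the composite
\[ Q\to H\times T^{16}\to \Sigma^{16}H\to P^{18} \]
of a projection, a collapse map and the suspended retraction. The map $\Psi$ commutes with translations in $\tau$ and is supported in $\{|x|<\frac14\}$. So the construction above gives a new smooth symplectic structure $N'$ on
\[ N=\R/\Z\times\R/\Z\times Q\times \R^{24}/\Z^{24}, \]
and the identity $N\to N'$ is a symplectic homeomorphism. The difference of the smooth structures is the pull-back of $\pm M(\Phi)$ along
\[ N\to H\times T^{41}\to\Sigma^{41}H\to P^{43}. \]
Each of these maps has a stable right inverse. As $\Top/O$ is an infinite loop space, \eqref{eq:Phi} shows that the smooth structures are not concordant.

The passage from concordance to diffeomorphism is standard; compare \cite{F-G}. Suppose $f\colon N\to N'$ is a diffeomorphism. Since $N$ is a nilmanifold, Malcev's theorem realises every automorphism of $\pi_1N$ by a diffeomorphism of $N$. We may therefore assume that $f$ is homotopic to the identity. By Farrell and Hsiang \cite{F-H}, a self-homotopy equivalence of $N\times[0,1]$ which is a homeomorphism on the boundary is homotopic, relative to the boundary, to a homeomorphism. So $f$ is topologically pseudo-isotopic to the identity. This makes the two smooth structures concordant, a contradiction.
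\end{proof}

For Theorem \ref{thm:existence} we need three results from contact topology.
\begin{enumerate}
\item[(C1)] In every even dimension there is a connected Liouville domain with disconnected boundary \cite[Theorem C]{M-N-W}.
\item[(C2)] Let $(Y^{2n-1},\xi)$ be a closed cooriented contact manifold and $r\leq n-2$. A map $S^r\to Y$ along which $\xi$ is a trivial complex bundle is homotopic to an isotropic embedding with trivial symplectic normal bundle. A Weinstein $(r{+}1)$-handle can be attached along it. This is Gromov's subcritical $h$-principle together with Weinstein's construction; see \cite{C-E}.
\item[(C3)] Every closed connected cooriented contact manifold is the concave boundary of a compact symplectic manifold \cite{Co-E, L}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We will change the smooth structure near the boundary of a Liouville domain, and then attach a cap to the new boundary.

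\smallskip\noindent\emph{The domain.}
Let $Z$ be a $44$-dimensional domain as in (C1). Choose an arc joining two of its boundary components, and a map $Z/\del Z\to S^1$ of degree one on the arc.

Using (C2), attach a $3$-handle and a $4$-handle to the $20$-ball to obtain a Weinstein domain $Q_0\simeq P^4$. Both $Q_0$ and $\del Q_0$ are simply connected, and $H_*(Q_0,\del Q_0)$ consists of $\Z/7$ in degree $16$ and $\Z$ in degree $20$. Since $\pi_{19}P^{17}=0$, there is a map $Q_0/\del Q_0\to P^{17}$ which is an isomorphism on $H_{16}$. The relative Hurewicz theorem gives a map $(\mathrm{Cone}\,P^{16},P^{16})\to(Q_0,\del Q_0)$ which is also an isomorphism on $H_{16}$.

Let $Q$ be the product of the completions of $Z$ and $Q_0$. Apply Lemma \ref{lem:alexander} to the resulting map $c\colon Q\to S^1\wedge P^{17}=P^{18}$, which we take to be supported in the interior of $Z\times Q_0$. On $\C$ use the coordinates $\tau=\pi|w|^2$ and $t=\arg(w)/2\pi$. For large $T$, let
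\[ W=Z\times Q_0\times D^{24}\times\{\tau\leq T\}\subset V\times\C, \]
with corners rounded away from $K\times\C$. This is a $90$-dimensional Liouville domain for the form $\lambda_V+\tau\,dt$. The new smooth symplectic structure is defined on the complement of $K\times\{0\}$. Along $\del W$, its difference $\delta$ from the old smooth structure is the pull-back of $\pm M(\Phi)$ under a collapse map $\del W\to P^{43}$.

Put $D=[0,1]\times\mathrm{Cone}\,P^{16}\times D^{24}$, with the boundary $\del D$ it has as a product of pairs. The arc and the map of the cone give
\[ \iota\colon P^{43}\simeq\del(D\times D^2)\to\del W. \]
This is null-homotopic in $W$, since $D$ is contractible. Its composite with $\del W\to P^{43}$ is the equivalence $\del(D\times D^2)\to\Sigma(D/\del D)\simeq P^{43}$. Hence
\begin{equation}\label{eq:delta}
\iota^*\delta\neq0.
\end{equation}

\smallskip\noindent\emph{The new boundary.}
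Move $\del W$ in the $\tau$-direction, replacing $\{\tau=T\}$ by $\{\tau=T-h(t,v)\}$ over $K$. We keep the notation $W$ and $\iota$, and put $Y=\del W$. In the chart $\Psi$ this part of $Y$ is given by $\tau=T$, so $Y$ is smooth for the new structure.

Choose a function $\chi(t)$ which is $0$ for $t\leq\frac13$ and $1$ for $t\geq\frac23$. In the chart $\Psi$, consider
\[ \beta=T\,dt+\lambda_V-d\bigl(\chi(t)\,S\circ\varphi^{-1}\bigr). \]
By (a) and (d), the form $\Psi^*\beta$ agrees with the old contact form if $t\notin[\frac13,\frac23]$ or $v\notin K$. So $\beta$ extends to a smooth primitive of the new symplectic form restricted to $Y$. In the chart, the kernel of $d\beta$ is spanned by $\del_t$, and $\beta(\del_t)=T-\chi'\,S\circ\varphi^{-1}$ is positive for large $T$. Thus $Y$ is a convex boundary of contact type for the new structure. It is connected, because $W$ is a product with a $2$-disk.

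\smallskip\noindent\emph{The cap.}
The restriction of $\iota$ to $S^{42}$ has finite order in $\pi_{42}Y$. As $\pi_{42}BU(44)\cong\Z$, the contact structure is trivial along it, and (C2) lets us attach a $43$-handle. In the resulting cobordism, $\iota$ factors up to homotopy through a map from $S^{43}$. This map can be pushed into the outgoing boundary, since the dual handle has index $47$. As $\pi_{43}BU(44)=0$, we can apply (C2) again to kill it with a $44$-handle.

Now close up the outgoing boundary by (C3). We obtain a compact smooth symplectic manifold $C$, with concave boundary $Y$, in which $\iota$ is null-homotopic. Put
\[ X=W\cup_Y C. \]
Let $C^+$ be the union of $C$ with an open collar of $Y$ in $W$, carrying the new structure. Then $C^+$ is a smooth symplectic manifold. Old Darboux charts on $\mathrm{int}\,W$ and small Darboux charts on $C^+$ make $X$ a closed topological symplectic manifold.

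Suppose $X$ had a smooth structure. Compare it with the given structures on $\mathrm{int}\,W$ and on $C^+$. On the collar, this writes $\delta$ as the difference of a class which extends over $\mathrm{int}\,W$ and a class which extends over $C^+$. After pushing $\iota$ into the collar, it is null-homotopic in both of these sets. So $\iota^*\delta=0$, contradicting \eqref{eq:delta}.

For higher dimensions take $X\times(S^2)^r$. A smooth structure on it would restrict to $X\times\R^{2r}$, and would smooth $X$ by the product structure theorem \cite[Essay I]{K-S}.
\end{proof}

We turn to the four lemmas.

\begin{proof}[Proof of Lemma \ref{lem:plumbing}]
Use coordinates $(q,p,z)\in\R^l\times\R^l\times\C^m$, and let $\lambda$ be the radial Liouville form on $\C^m$. The standard symplectic form is
\[ \omega=d(q\cdot dp+\lambda)=d(-p\cdot dq+\lambda). \]
We suppress the parameters in $S^k$ and $L$. All choices below are continuous in them and trivial at the base points, and all constants are uniform by compactness.

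\smallskip\noindent\emph{The commutator.}
Represent $g$ by diffeomorphisms $(p,z)\mapsto(g_z(p),z)$ supported in $\{|p|<1,\ |z|<1\}$. Let $B\subset\R^{2l+2m}$ be the set $\{|p|\leq1,\ |z|\leq1\}$. The diffeomorphism
\[ G_0(q,p,z)=\bigl((D_pg_z)^{-T}q,\ g_z(p),\ z\bigr) \]
is supported in $B$. It satisfies
\[ G_0^*\omega=\omega+d\theta,\qquad \theta=q\cdot(D_pg_z)^{-1}(\del_zg)\,dz. \]
Along $\{q=0\}$ the form $\theta$ vanishes, and $\omega+r\,d\theta$ has the shape $dq\wedge(dp+rE\,dz)+d\lambda$ for a matrix $E$. It is therefore non-degenerate there for all $r\in[0,1]$. Moser's vector field for this path is thus defined near $\{q=0\}$, and vanishes on $\{q=0\}$ and outside $B$. Cut it off in $q$, and precompose $G_0$ with its time-one map. The result is a diffeomorphism $G$ which is isotopic to $G_0$ with support in $B$, preserves $\{q=0\}$, and is symplectic on $\{|q|<\rho\}$ for some $\rho>0$.

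Choose $\epsilon>0$ such that $G^{-1}\{|q|\leq2\epsilon\}\subset\{|q|<\rho\}$, and put $A=\{|q|\leq\epsilon\}$. Represent $a$ by an $S^k$-family of smooth maps $\R^l\to U(m)$ supported in $\{|q|<\epsilon\}$. The map $(q,z)\mapsto a(q)z$ pulls $\lambda$ back to $\lambda+b(q,z)\cdot dq$ for a vector-valued function $b$. Hence
\[ F(q,p,z)=\bigl(q,\ p+b(q,z),\ a(q)z\bigr) \]
preserves $-p\cdot dq+\lambda$ and is supported in $A$. By the choice of $\epsilon$, the conjugate $G^{-1}FG$ is symplectic everywhere. So is
\[ \Phi=G^{-1}F^{-1}GF. \]

The set $\Delta=A\cap B$ is compact. Suppose $x\notin\Delta\cup F^{-1}\Delta\cup G^{-1}\Delta$. If $x\in A$, then neither $x$ nor $Fx$ lies in $B$. If $x\notin A$, then $Gx\notin A$. In both cases $GFx=FGx$. Thus $\Phi$ has compact support. It is the identity when either parameter is the base point, so it defines a map $\Sigma^kL\to\Symp_c(\R^{2l+2m})$.

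\smallskip\noindent\emph{The class $\gamma$.}
We join $G$ to the identity through homeomorphisms supported in $B$. First deform it to $G_0$, and use polar decomposition to replace $(D_pg_z)^{-T}$ by $D_pg_z$. By the Alexander trick, the derivative of $g$ is null-homotopic as a compactly supported map to the group $\Top_l$ of homeomorphisms of $\R^l$; see \cite[\S3]{C-S-S2}. This deforms our map to $(q,g_z(p),z)$. Finally apply the Alexander trick to $g_z$.

Call this isotopy $\mathbf G$. The map $\kappa(\mathbf G)$ is trivialised at both ends of the isotopy and outside $B$. Since the $q$-space is contractible, it defines a class $\gamma\in[\Sigma^{l+2m+1}L,\Top/O]$. Up to sign, the underlying vector bundle of $\gamma$ is clutched by the derivative of $G$ along $\{q=0\}$. We may replace $G$ by $G_0$ here, whose derivative is block triangular with diagonal blocks $(D_pg_z)^{-T}$, $D_pg_z$ and $1$. This is stably twice the derivative of $g$.

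\smallskip\noindent\emph{The Morlet class.}
The argument for compact support also applies to $\mathbf\Phi=\mathbf G^{-1}F^{-1}\mathbf GF$. So $\mathbf\Phi$ is a compactly supported topological isotopy between $\Phi$ and the identity, and $M(\Phi)=\pm\kappa(\mathbf\Phi)$. Since $F$ is smooth, applying \eqref{eq:cocycle} to $\mathbf GF=F\mathbf G\mathbf\Phi$ gives
\[ \kappa(\mathbf\Phi)\simeq\kappa(\mathbf G)\circ F-\kappa(\mathbf G)\circ\mathbf\Phi. \]
This respects the trivialisations at infinity. Indeed, in the two cases considered above, either $\mathbf G$ is the identity near $x$ and $Fx$, so that both terms are trivial, or $F$ is the identity near $x$ and $\mathbf Gx$, so that the two terms coincide.

We now make three deformations, during each of which the difference remains compactly supported. In the last term, deform $\mathbf\Phi$ to the identity by the Alexander trick. Replace $\kappa(\mathbf G)$ by a representative $\gamma$ which is independent of $q$. Then scale $b$ to zero. The result is
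\[ \gamma(p,a(q)z)-\gamma(p,z). \]
This is the composite of $\gamma$ with the stable difference between the action map $S^{k+l}_+\wedge S^{l+2m}\to S^{l+2m}$ of $a$ and the projection, smashed with $\Sigma L$. That difference factors through $S^{k+l}\wedge S^{l+2m}$, where it is $\pm J(a)$ by the definition of $J$.
\end{proof}

In the next two proofs, $i\colon S^{m-1}\to P^m$ and $\pi\colon P^m\to S^m$ denote the inclusion and the pinch map. We use the Adams maps $v\colon P^{m+12}\to P^m$ \cite{A}, which exist for $m\geq3$ \cite{C-N}. They induce isomorphisms on real $K$-theory, and $\pi vi$ is stably an element $\alpha_1$ of order $7$.

\begin{proof}[Proof of Lemma \ref{lem:derivative}]
Morlet's equivalence $\Diff_c(\R^6)\simeq\Omega^7(\Top_6/O_6)$ identifies the derivative map, up to sign, with the map induced by $\Top_6/O_6\to BO_6$; see \cite{B-L}, \cite[Essay V]{K-S} and \cite{C-S-S2}. By Cerf's theorem,
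\[ \pi_7(\Top_6/O_6)\cong\pi_7(\Top/O)=\Theta_7\cong\Z/28. \]
An element of order $7$ extends to a map $x\colon P^8\to\Top_6/O_6$, which is non-zero in $[P^8,\Top/O]$.

At the prime $7$ the space $BG$ is $11$-connected, so $[P^9,B\Top]\cong[P^9,G/\Top]=0$. By exactness, $x$ has non-zero image in $[P^8,BO]$. Therefore $xv^2$ has non-zero image in $[P^{32},BO]$. Let $g$ be the map corresponding to $xv^2$ under Morlet's equivalence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alpha}]
We localise at $7$. The cokernel of $J$ vanishes below degree $82$ \cite{R}. Hence $\Theta_{32}=0$ and $\pi_{43}(G/O)=0$, and Kervaire and Milnor's formula \cite{K-M, M-M} gives
\[ \Theta_{31}=bP_{32}\cong\Z/7,\qquad \Theta_{43}=bP_{44}\cong\Z/49. \]
Here we use $2^{15}-1=7\cdot31\cdot151$ and $2^{21}-1=7^2\cdot127\cdot337$. The relevant Bernoulli numerators, $3617$ and $131\cdot593$, are prime to $7$.

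Let $0\neq\gamma\in[P^{32},\Top/O]$. Since $\Theta_{32}=0$, the class $\gamma i$ generates $\Theta_{31}$. The maps $\alpha_1\wedge1$ and $i\pi v$ from $P^{43}$ to $P^{32}$ lie in the stable range, and agree up to sign on the bottom cell. Thus
\[ \alpha_1\wedge1=\pm i\pi v+y\pi \]
for some $y\in\pi_{43}P^{32}$. The mod $7$ Moore spectrum has exponent $7$, so $7y=0$. It follows that $\gamma y\in\Z/49$ is divisible by $7$, and hence that $\gamma y\pi=0$. We are left to show that $\gamma i\pi v\neq0$.

Let $\del\colon\Omega(G/\Top)\to\Top/O$ be the connecting map. Then $\gamma i=\del w$ for a generator $w$ of $\pi_{31}\Omega(G/\Top)$. By Sullivan's equivalence $G/\Top\simeq BO$ at odd primes \cite{M-M}, the class $w\pi v$ is non-zero in
\[ [P^{43},\Omega(G/\Top)]=\pi_{44}(G/\Top)/7. \]
The kernel of $\del$ on this group is the image of $[P^{44},G/O]=\pi_{44}(G/O)/7$. This image is zero, because $\pi_{44}(G/O)\to\pi_{44}(G/\Top)\cong\Z_{(7)}$ has cokernel $\Z/49$. So $\gamma i\pi v=\del(w\pi v)\neq0$.
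\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alexander}]
After a homotopy we may assume that $y\mapsto\Phi_y:=\Phi(c(y))$ is smooth; this is done by approximating in the generating function charts of $\Symp_c(\R^{24})$. We may also assume that each $\Phi_y$ is supported in the unit ball, and that $\Phi_y=\id$ outside a compact set $K_Q\subset Q$, as close as we like to the support of $c$.

Let $\lambda$ be the radial Liouville form on $\R^{24}$. Since each $\Phi_y$ is symplectic, the map $(y,x)\mapsto\Phi_y(x)$ pulls $\lambda$ back to $\lambda+dR+\eta$. Here the function $R$ and the $1$-form $\eta$ are supported in $K_Q\times D^{24}$, and $\eta$ vanishes on vectors tangent to $\R^{24}$.

Let $s(t)$ be a smooth function with $0\leq s\leq\epsilon_0$ and $|s'|\leq\epsilon_0$, for a small constant $\epsilon_0<\frac14$. Put $K=K_Q\times\{|x|\leq\epsilon_0\}$. Where $s>0$, define
\[ f(\tau,t,y,x)=\bigl(\tau,\ t,\ y,\ s\,\Phi_y(x/s)\bigr). \]
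Multiplying $x$ by the function $s(t)$ multiplies $\lambda$ by $s^2$. Consequently
\[ f^*\lambda=\lambda+d\bigl(s^2R(y,x/s)\bigr)+\theta,\qquad \theta=s^2\eta(y,x/s)-2ss'R(y,x/s)\,dt. \]
The form $\theta$ is supported in $\{y\in K_Q,\ |x|\leq s\}$. For a fixed product metric,
\[ |\theta|\leq C s\qquad\text{and}\qquad|d\theta|\leq C\epsilon_0, \]
with $C$ independent of $s$. Note that $s''$ does not occur in $d\theta$, since $dt\wedge dt=0$.

For small $\epsilon_0$, the forms $\omega_r=\omega+r\,d\theta$, $r\in[0,1]$, are therefore uniformly non-degenerate. Define $X_r$ by $\omega_r(X_r,-)=-\theta$. Evaluating this equation on $\del_\tau$ gives $dt(X_r)=0$. Moreover, $X_r$ is independent of $\tau$, has size $O(s)$, and vanishes where $\theta$ does. So its flow $m_r$ exists for $r\in[0,1]$, and
\[ \Psi_s=f\circ m_1 \]
is a symplectomorphism of $\{s>0\}$. It preserves $t$, commutes with translations in $\tau$ and moves points by $O(s)$. Hence it extends by the identity over $\{s=0\}$ to a homeomorphism of $\R^2\times V$. Over any open $t$-interval, $\Psi_s$ depends only on the restriction of $s$ to that interval. If $s$ is constant there, then $\Psi_s$ is the product of the identity with a symplectomorphism of $V$.

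Choose $s$ non-decreasing, zero for $t\leq\frac13$, positive for $t>\frac13$ and constant for $t\geq\frac23$. Put $\Psi=\Psi_s$. Then (a) holds.

For (b), choose an everywhere positive function $s_\epsilon$, with the same bounds, which equals $s$ where $s\geq\epsilon$ and is at most $\epsilon$ elsewhere. Then $\Psi_{s_\epsilon}$ is a symplectomorphism of the whole of $\R^2\times V$. It agrees with $\Psi$ where $s>\epsilon$, and elsewhere both maps move points by $O(\epsilon)$. The same holds for the inverses.

For (c), the maps $f\circ m_r$, extended by the identity, form an isotopy from $f$ to $\Psi$ which is smooth on the regions in (a). So $\kappa(\Psi)\simeq\kappa(f)$ relative to those regions. But $f$ is the Alexander isotopy from the identity to a rescaling of the family $\Phi\circ c$, so $\kappa(f)$ is the pull-back of $\pm M(\Phi)$.

For (d), work on $V$ with $s$ constant. The class of $\varphi^*\lambda_V-\lambda_V$ is exact by the following computation. We have $f^*\lambda_V=\lambda_V+\theta+dS_0$ with $S_0$ supported in $K$: this is the formula above when $\lambda_V=\lambda_Q+\lambda$, and any primitive differs from one of this form by an exact form. Also
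\[ \tfrac{d}{dr}\,m_r^*(\lambda_V+r\theta)=d\,m_r^*\bigl((\lambda_V+r\theta)(X_r)\bigr). \]
Integrating over $r$ gives a function $S$ supported in $K$, as required.
\end{proof}

\section{Concluding remarks}\label{s:cr}

We comment on the ingredients and on what is left open.

\medskip\noindent\textbf{1.}
The bundle over $P^8$ in the proof of Lemma \ref{lem:derivative} is Milnor's example of a stably non-trivial vector bundle which is topologically trivial \cite[\S9]{M}. The idea of propagating $\Theta_7$ through the homotopy of $\Diff_c(\R^6)$ by composition methods is taken from \cite{C-S-S1}. Moore spaces are needed here because, over spheres, the derivative is always stably trivial. The formula in Lemma \ref{lem:plumbing} is a relative of Bredon's description of commutators with linear actions as composition products \cite{Br}.

\medskip\noindent\textbf{2.}
The domain $Z$ in the proof of Theorem \ref{thm:existence} is there because we do not control the topology of the caps in (C3). It has a compactly supported cohomology class of degree one, however large its dimension. This puts the map $\iota$ below the middle dimension, so that it can be killed by Weinstein handles before the cap is attached. We have not tried to optimise the dimensions $46$ and $90$.

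\medskip\noindent\textbf{3.}
The homeomorphism $\Psi$ is a smooth symplectomorphism away from the submanifold $\{t=\frac13,\ x=0\}$, which has codimension $25$. Our examples are thus smooth symplectic manifolds outside a small set, and the method says nothing about Hofer's question on spheres.

\medskip\noindent\textbf{4.}
By smoothing theory, the tangent microbundle of the manifold in Theorem \ref{thm:existence} has no stable vector bundle structure, complex or real. In Theorem \ref{thm:uniqueness}, on the other hand, the two stable tangent bundles agree, because $[P^{43},BO]=0$. The same happens for every class produced by Lemma \ref{lem:plumbing}, since a commutator of this kind has zero image in the cohomology theory of $BO$ whenever $J(a)$ acts trivially on it, which is the case for $k+l>2$. On this limited evidence we suggest:

\begin{conjecture}
If $h\colon N\to N'$ is a symplectic homeomorphism between smooth symplectic manifolds, then $h^*TN'$ and $TN$ are stably isomorphic real vector bundles.
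\end{conjecture}

\end{document}
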